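\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\be}{\mathbf e}
\newcommand{\bb}{\mathbf b}
\newcommand{\bk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\den}{den}
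\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SL}{SL}

\title{The Duffin--Schaeffer theorem on minuscule flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Duffin--Schaeffer theorem, with an asymptotic formula for the number of solutions, on every split minuscule flag variety of dimension at least two. The approximation function is an arbitrary function of the usual height. The main examples are the Grassmann varieties. The proof combines an adelic count of close pairs of rational points with a spectral gap for toral automorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Let $\psi:\N\to[0,+\infty)$ be a function. The theorems of Khintchine and Schmidt \cite{Sch} describe the solutions of
\[
|x-p/q|<\psi(q)
\]
for almost every real $x$, under a monotonicity assumption. Duffin and Schaeffer \cite{DS} conjectured that for reduced fractions no assumption is needed: there should be infinitely many solutions almost surely if and only if $\sum_q\varphi(q)\psi(q)$ diverges. Koukoulopoulos and Maynard \cite{KM} proved this, and the corresponding asymptotic formula was obtained in \cite{ABH,KMY}. For $\R^d$ with $d\geq2$, see Gallagher \cite{Gal65}, Pollington and Vaughan \cite{PV}, and O'Reilly \cite{OR}.

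\medskip
On flag varieties, the monotone theory is due to de Saxc\'e \cite{dS}, Pfitscher \cite{P24,P25}, and Pfitscher and Yu \cite{PY}. The purpose of this paper is to remove monotonicity on Grassmann varieties and, more generally, on minuscule flag varieties. In particular, the heights of the approximations may be confined to any set of integers, however sparse.

\subsection{Main results}
Let $X\subseteq\mathbb P(V)$ be a split minuscule flag variety over $\Q$ of dimension $d\geq2$, in its Pl\"ucker embedding (Section~\ref{sec:flag}). Thus $X$ is a Grassmann variety, a split quadric of even dimension at least four, a spinor variety, the Cayley plane or the Freudenthal variety. Let $\iota$ be its Fano index and put $\beta=\iota/d$.

The space $V$ has a standard basis of weight vectors. The \emph{height} of $v\in X(\Q)$ is the usual one: $H(v)=\|\mathbf v\|_\infty$, where $\mathbf v$ is a primitive integer vector representing $v$. We give $X(\R)$ the Riemannian distance $d(\cdot,\cdot)$ and the volume induced by the Euclidean unit sphere of $V(\R)$.

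The open set of $X$ where the first Pl\"ucker coordinate is non-zero is an affine space $U\simeq\mathbb A^d$. The \emph{denominator} $\den(u)$ of $u\in U(\Q)$ is the absolute value of the first coordinate of a primitive vector representing $u$. The analogue of Euler's function is
\[
\varphi_X(q)=\#\{u\in U(\Q)/U(\Z):\den(u)=q\}.
\]
It is multiplicative and of size $q^{\iota-1+o(1)}$; see \eqref{eq:phi}. Define
\begin{gather*}
\cN_\psi(x,T)=\#\{v\in X(\Q):d(x,v)<\psi(H(v)),\ H(v)\leq T\},\\
\Psi(T)=\sum_{q\leq T}\varphi_X(q)\psi(q)^d,\qquad
\varkappa(x)=\frac{\pi^{d/2}}{\Gamma(\frac d2+1)}\Big(\frac{\|\mathbf x\|_2}{\|\mathbf x\|_\infty}\Big)^{\iota}\quad\text{for }x=[\mathbf x].
\end{gather*}
Let $W(\psi)$ be the set of $x\in X(\R)$ for which $\cN_\psi(x,T)$ is unbounded.

\begin{thmx}[Duffin--Schaeffer theorem]\label{thm:A}
Let $\psi:\N\to[0,+\infty)$ be arbitrary. The set $W(\psi)$ has full measure if $\sum_q\varphi_X(q)\psi(q)^d$ diverges, and measure zero otherwise.
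\end{thmx}

\begin{thmx}[Counting without monotonicity]\label{thm:B}
There exists $\eps>0$, depending only on $X$, with the following property. Let $\psi:\N\to[0,+\infty)$ tend to zero, and suppose that $\Psi(T)\to+\infty$. Then, for almost every $x\in X(\R)$, as $T\to+\infty$,
\[
\cN_\psi(x,T)=\varkappa(x)\,\Psi(T)\Big(1+O_{x,\psi}\Big(\Psi(T)^{-\eps}+\sup_{q>\Psi(T)^\eps}\psi(q)\Big)\Big).
\]
\end{thmx}

\begin{remark}
The supremum comes from comparing Riemannian balls with ellipsoids. If $\psi(q)=O(q^{-\tau})$ for some $\tau>0$, the error term saves a power of $\Psi(T)$. In affine coordinates the saving holds for every $\psi\leq1$; see Proposition~\ref{prop:torus}.
\end{remark}

The third theorem concerns the points of one given height. There are $O(\varphi_X(q))$ points of height $q$, so the range of radii below is optimal.

\begin{thmx}[Equidistribution of the points of a single height]\label{thm:C}
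There exists $\eps>0$ such that the following holds for all $q\geq1$ and $0<r\leq1$ with $\mu:=\varphi_X(q)r^d\geq1$. For all $x\in X(\R)$ outside a set of measure $O(r+\mu^{-\eps})$,
\[
\#\{v\in X(\Q):H(v)=q,\ d(x,v)<r\}=\varkappa(x)\,\mu\,\big(1+O(r+\mu^{-\eps})\big).
\]
\end{thmx}

\subsection{Context and applications}
De Saxc\'e \cite{dS} proved Khintchine's theorem on flag varieties and computed the almost sure exponent, which here is $\beta$. On rank one flag varieties with abelian unipotent radical, Pfitscher \cite{P24} counted the approximations for $\psi(q)\asymp q^{-\tau}$ with $\tau<\beta$, and for $\psi(q)=cq^{-\beta}$. He then obtained an error term in the second case \cite{P25}. Huang and de Saxc\'e \cite{HdS} studied the related problem of local distribution. The closest result to ours is that of Pfitscher and Yu \cite{PY}, who count approximations on Grassmann varieties for all non-increasing $\psi$, and who allow the two subspaces to have different dimensions.

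These works count points whose height ranges over an interval. We know of no earlier result for general $\psi$ on $\Gr_{k,n}$ when $2\leq k\leq n-2$. Rational points of one denominator are studied in \cite{EMSS,ELS}, but for the common denominator of the matrix entries, and for a different equidistribution problem.

On Grassmann varieties our criterion takes a simple form. Write $\sigma(q)$ for the sum of the divisors of $q$.

\begin{thm}\label{thm:Gr}
Let $2\leq k\leq n-2$, and let $\psi:\N\to[0,+\infty)$ be arbitrary. For almost every $k$-dimensional subspace $x\subseteq\R^n$, the inequality $d(x,v)<\psi(H(v))$ has infinitely many solutions in rational $k$-dimensional subspaces $v$ if the series
\[
\sum_{q\geq1}q^{n-2}\,\sigma(q)\,\psi(q)^{k(n-k)}
\]
diverges, and finitely many if it converges.
\end{thm}

We also obtain Jarn\'ik's theorem without monotonicity.

\begin{thm}\label{thm:Jarnik}
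Let $X$ be as in Theorem~\ref{thm:A}, let $\psi$ be arbitrary, and let $0<s<d$. The $s$-dimensional Hausdorff measure of $W(\psi)$ is infinite if $\sum_q\varphi_X(q)\psi(q)^s$ diverges, and zero otherwise.
\end{thm}

As another example, Theorem~\ref{thm:B} shows that almost every $x$ has $(\varkappa(x)+o(1))\log\log T$ approximations $v$ of \emph{prime} height at most $T$ with $d(x,v)<H(v)^{-\beta}$.

\begin{remark}
Without monotonicity, the choice of height matters. For a generic norm on $V(\R)$, distinct rational points have distinct heights. One can then support $\psi$ on the rational points of a small ball, and the dichotomy fails. We do not know whether Theorem~\ref{thm:A} holds for the Euclidean height used in \cite{P24,PY}. For monotone $\psi$, the asymptotic formula for that height follows from Theorem~\ref{thm:B} (Section~\ref{sec:Euclid}). Our proof does not cover non-split groups, odd-dimensional quadrics or Lagrangian Grassmannians.
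\end{remark}

\subsection{Method}
Near almost every point of $X(\R)$, the height is the denominator in one of the standard charts. We may therefore work on the torus $U(\R)/U(\Z)$, with the finite sets $A_q$ of points of denominator $q$.

The arithmetic step bounds the number of pairs $(u,u')\in A_q\times A_{q'}$ at distance at most $r$, for individual $q$ and $q'$. We apply Gaussian elimination to $u'-u$ and average over a unipotent group. For differences of maximal rank, this leaves a sum of local densities over the principal minors. Differences of lower rank lie in smaller flag varieties, which we count with the Gindikin--Karpelevich formula, in the spirit of \cite{FMT}. On Grassmann varieties a small proportion of the points must first be discarded. This reflects the failure of square integrability found in \cite{P25} and handled by truncation in \cite{PY}.

The analytic step turns this upper bound into an asymptotic formula. Each $A_q$ is invariant under a group of toral automorphisms that has a spectral gap. By a Poincar\'e inequality, it suffices to compare the counting function $F$ with $F\circ\gamma$ for finitely many $\gamma$. The difference is a sum of bumps of mean zero, so different scales are almost orthogonal, and no estimate for overlaps between different scales is needed. This step is a quantitative form of the idea behind Gallagher's zero-one law \cite{Gal61}. The same spectral gap was applied to a different shrinking target problem in \cite{Fin}.

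\subsection{Notation and conventions}
The relations $A\lesssim B$ and $A=O(B)$ mean $|A|\leq CB$, and $A\asymp B$ means $A\lesssim B\lesssim A$. Unless otherwise indicated, the positive constants $C,\delta$ and all implied constants depend only on $X$. They may change from line to line.

The symbol $\lambda(q)$ denotes a function of the form $\prod_{p\mid q}(1+Cp^{-\delta})$, which may also change from line to line. Products of such functions are bounded by functions of the same form. Expanding the product over the divisors of $q$ gives $\sum_{q\leq x}\lambda(q)\lesssim x$.

We write $\Af$ for the finite adeles. Haar measures on unipotent groups over $\Q_p$ or $\Af$ give mass one to the integral points.

\section{Notation and preliminary results}

In this section we also allow $X=\mathbb P^1$, except in Section~\ref{sec:gap}.

\subsection{Flag variety and standing assumptions}\label{sec:flag}
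Let $G$ be a simply connected simple Chevalley group of type $A$, $D$ or $E$. Fix a split maximal torus $\mathbf T$ and a system of positive roots. We normalize $(\theta,\theta)=2$ for all roots $\theta$, and write $\hgt\theta$ for the sum of the coefficients of $\theta$ in the simple roots. Let $\alpha$ be a simple root with coefficient one in the highest root, and let $\varpi$ be its fundamental weight.

Let $V$ be the irreducible representation with lowest weight $-\varpi$. Its weights form one Weyl orbit. It has a $\Z$-basis of weight vectors in which the root subgroups act by $x_\theta(t)=1+tE_\theta$, where $E_\theta$ sends each basis vector to zero or to a basis vector up to sign. The standard lifts of the reflections act by signed permutations, transitively on the coordinates. Let $\be$ be the lowest basis vector, and put $X=G\cdot[\be]$.

Let $U$ be generated by the roots in $\Phi_U=\{\theta:(\theta,\varpi)=1\}$, and $M$ by the roots with $(\theta,\varpi)=0$. Let $\cW\subseteq M(\Z)$ be the finite group generated by the lifts of the reflections of $M$. The group $U$ is abelian. We write it additively, with coordinates $(u_\theta)$ and the supremum norm, and identify $u$ with $[u\be]\in X$. The group $M$ fixes $\be$ and acts linearly on $U$ by conjugation, written $g\cdot u$.

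For a vector $y$ over $\Af$, put $\den(y)=\prod_p\|y\|_p$, where $\|\cdot\|_p$ is the supremum norm. Then $\den(u)=\den(u\be)$. Put
\[
\Omega=U(\R)/U(\Z),\qquad A_q=\{u\in U(\Q)/U(\Z):\den(u)=q\},\qquad A_S=\bigcup_{q\in S}A_q .
\]
The sets $A_q$ are invariant under $M(\Z)$. For a unipotent group $Y$ generated by root subgroups, $\langle Y\rangle$ denotes the sum of its roots.

\subsection{Gaussian elimination}\label{sec:gauss}
Define $\gamma_1,\dots,\gamma_\rho$ inductively. Let $\Phi_i$ be the set of roots in $\Phi_U$ orthogonal to $\gamma_1,\dots,\gamma_{i-1}$, and let $\gamma_i$ be an element of $\Phi_i$ with minimal $\hgt$. The process stops when $\Phi_{\rho+1}$ is empty. Thus $\gamma_1=\alpha$. We use the following classical facts \cite{Moore,MRS,RRS}, which can also be checked on each line of the table below.

\begin{enumerate}
\item[(a)] A root $\theta\in\Phi_U$ other than the $\gamma_i$ has product $1$ with one or two of the $\gamma_i$, and is orthogonal to the others. Each pair of indices occurs for $a$ roots, and each single index for $b$ roots.
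\item[(b)] The reflections of $M$ that fix $\gamma_1,\dots,\gamma_{i-1}$ generate a group acting transitively on $\Phi_i$. The Weyl group of $M$ induces every permutation of the $\gamma_i$.
\item[(c)] The $\gamma_i$ are Weyl conjugate to a set of simple roots. In particular, they are part of a basis of the root lattice.
\end{enumerate}
\[
\begin{array}{l|c|c|c|c|c|c}
X&d&\iota&\rho&a&b&\omega_j\ \ (1\leq j<\rho)\\ \hline
\Gr_{k,k+m},\ k\leq m&km&k+m&k&2&m-k&\varpi_{k-j}+\varpi_{k+j}\\
\text{quadric},\ d\geq6\text{ even}&d&d&2&d-2&0&\varpi_2\\
\text{spinor variety of }D_n&\binom n2&2n-2&\lfloor n/2\rfloor&4&2n-4\rho&\varpi_{n-2j}\\
\text{Cayley plane}&16&12&2&6&4&\varpi_3\\
\text{Freudenthal variety}&27&18&3&8&0&\varpi_6,\ \varpi_1
\end{array}
\]
Here $\omega_j=2\varpi-\gamma_1-\dots-\gamma_j$, in Bourbaki's numbering. We have $\langle U\rangle=\iota\varpi$ and
\begin{equation}\label{eq:numerology}
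\iota=2+a(\rho-1)+b,\qquad \beta\leq2/\rho,\qquad 2ad=\iota(\iota+a-2)\ \text{ outside type }A.
\end{equation}

Let $N_i\subseteq M$ be generated by the roots orthogonal to $\gamma_1,\dots,\gamma_{i-1}$ that have product $-1$ with $\gamma_i$. These are the roots $\theta-\gamma_i$ with $\theta\in\Phi_i$ and $(\theta,\gamma_i)=1$, so they are positive. Their number is
\[
d_i=a(\rho-i)+b.
\]
The product $N_{\leq j}=N_1\cdots N_j$ is a group. Its roots are the positive roots of $M$ that are not orthogonal to all of $\gamma_1,\dots,\gamma_j$. Put $N=N_{\leq\rho}$. We identify $t=(t_1,\dots,t_j)$ with the \emph{diagonal} element $\prod_{i\leq j}x_{\gamma_i}(t_i)$ of $U$.

Let $U_i\subseteq U$ be spanned by $\Phi_i$. The group $N_i$ fixes $U_{i+1}$. An element of $N_i$ with coordinates $(y_\theta)$ sends $x_{\gamma_i}(t_i)$ to an element of $U_i$ with coordinate $t_i$ at $\gamma_i$, with coordinates $\pm t_iy_\theta$ at $\gamma_i+\theta$, and with a component in $U_{i+1}$. By induction, the map $(n,t)\mapsto u=n\cdot t$ is an open immersion of $N\times\mathbb G_m^\rho$ in $U$, and over $\Q_p$
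\begin{equation}\label{eq:jac}
du=\prod_i|t_i|_p^{d_i}\,dt\,dn .
\end{equation}

\begin{lemma}\label{lem:gauss}
Let $F$ be $\Q_p$, or $\Q$ with the real absolute value. Every non-zero $w\in U(F)$ can be written
\[
w=sn\cdot t,\qquad s\in\cW,\quad n\in N_{\leq j}(F),\quad t\in(F^\times)^j,\quad 1\leq j\leq\rho .
\]
Over $\Q$, we may take $n$ in a fixed bounded set and $|t_i|\lesssim\|w\|$. Over $\Q_p$, we may take $n$ integral and $\|w\|_p=|t_1|_p\geq\dots\geq|t_j|_p$.
\end{lemma}

\begin{proof}
Let $w\in U_i$ be non-zero. By (b), we can move its largest coordinate to $\gamma_i$. An element of $N_i$ with coordinates of absolute value at most one then clears the coordinates outside $\{\gamma_i\}\cup\Phi_{i+1}$. Repeat with the component in $U_{i+1}$. The later operations fix $x_{\gamma_i}$ and normalize $N_i$, so the Weyl elements can be collected on the left.
\end{proof}

For diagonal $t$ we have $t\be=\sum_I\big(\prod_{i\in I}t_iE_{\gamma_i}\big)\be$, and the terms have distinct weights. So for $u=sn\cdot t\in U(\Q_p)$ as in the lemma,
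\begin{equation}\label{eq:smith}
\|u\be\|_p=\prod_i\max(1,|t_i|_p).
\end{equation}
The same product bounds the operator norm of $u$ on $V(\Q_p)$. Hence
\begin{equation}\label{eq:submult}
\|(u'-u)\be\|_p\leq\|u\be\|_p\,\|u'\be\|_p .
\end{equation}

Let $\Delta_i(u)$ be the coordinate of $u\be$ along $E_{\gamma_1}\cdots E_{\gamma_i}\be$. The group $N$ raises weights, and $\hgt\gamma_1\leq\hgt\gamma_2\leq\cdots$. Therefore
\[
\Delta_i(n\cdot t)=t_1\cdots t_i .
\]
The integer polynomial $\Delta_i$ has degree $i$ and is absolutely irreducible \cite{MRS}. Indeed, it is a determinant, a Pfaffian, a quadratic form of rank $a+2$, or the Cartan cubic.

\subsection{The Gindikin--Karpelevich formula}
Let $\cR$ be the unipotent radical of a standard parabolic subgroup with Levi factor $L$. Let $\cR^-$ be the opposite radical, and let $N_L$ be generated by the positive roots of $L$. By the Iwasawa decomposition, every $y\in\cR(\Af)$ can be written
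\begin{equation}\label{eq:iwasawa}
y=y_0\,\tau\,n_L\,y^-,\qquad y_0\in G(\widehat\Z),\quad n_L\in N_L(\Af),\quad y^-\in\cR^-(\Af),
\end{equation}
with a unique $\tau=\tau(y)\in\mathbf T(\Q)$ on which all characters are positive. We write $\tau^\chi$ for $\chi(\tau)$.

The Gindikin--Karpelevich formula \cite{Lan}, applied to the Borel subgroup $\mathbf TN_L\cR^-$, gives the distribution of $\tau(y)$. For $f\geq0$,
\begin{equation}\label{eq:GK}
\int_{\cR(\Af)}f(\tau(y))\,dy=\sum_{(z_\theta)}f(\tau)\,\tau^{\langle\cR\rangle}\prod_\theta\frac{\varphi(z_\theta)}{z_\theta^{1+\hgt\theta}},\qquad\text{where }\tau=\prod_\theta\theta^\vee(z_\theta).
\end{equation}
Here $\theta$ runs over the roots of $\cR$, and the $z_\theta$ run over the positive integers. This is the usual product formula with its coefficients written out.

For $\cR=U$ we have $\den(y)=\tau^\varpi=\prod z_\theta$. It follows that
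\begin{equation}\label{eq:phi}
\sum_{q\geq1}\frac{\varphi_X(q)}{q^s}=\prod_{\theta\in\Phi_U}\frac{\zeta(s-\iota+\hgt\theta)}{\zeta(s-\iota+\hgt\theta+1)}.
\end{equation}
Since $\alpha$ is the only simple root in $\Phi_U$, we obtain, for $l\geq1$,
\begin{equation}\label{eq:phisize}
1-\frac1p\leq\frac{\varphi_X(p^l)}{p^{l(\iota-1)}}\leq1+\frac Cp,\qquad\text{and so}\qquad\frac{q^{\iota-1}}{\lambda(q)}\leq\varphi_X(q)\leq\lambda(q)\,q^{\iota-1}.
\end{equation}

\subsection{Small values of polynomials}
For a polynomial $f$ over $\Q_p$, let $\|f\|$ be the largest absolute value of a coefficient.

\begin{lemma}\label{lem:poly}
Let $f\neq0$ have degree at most $D$ in $D$ variables, and let $x$ be uniformly distributed in $\Z_p^D$. For every integer $l\geq1$,
\[
\mathbb P\big(|f(x)|_p\leq p^{-l}\|f\|\big)\leq\min\big(D/p,\ D^2p^{-l/D^2}\big).
\]
Consequently, $\E\,|f(x)|_p^{-\delta}\leq(1+Cp^{-1/2})\|f\|^{-\delta}$ for all sufficiently small $\delta>0$, with constants depending only on $D$.
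\end{lemma}

\begin{proof}
The first bound is the Schwartz--Zippel lemma. In one variable, factorization over $\overline\Q_p$ shows that $|f(x)|_p\leq p^{-l}\|f\|$ forces $x$ to be within $p^{-l/D}$ of a root. The second bound follows by induction on the number of variables. The minimum is $O(p^{-3/4-l/(4D^2)})$, and summing over $l$ gives the last assertion.
\end{proof}

\subsection{Spectral gap}\label{sec:gap}
Let $\cS$ consist of the identity and the elements $x_\theta(\pm1)$, for $\theta$ a root of $M$. Define an operator on $L^2(\Omega)$ by $\Pi f=|\cS|^{-1}\sum_{\gamma\in\cS}f\circ\gamma$.

A group of toral automorphisms that is irreducible over $\Q$ and not virtually abelian has a spectral gap \cite[Theorem 1]{BG}. This applies to the group generated by $\cS$, since $d\geq2$. Thus $\Pi$ has norm $\vartheta<1$ on the functions of mean zero.

For a measurable set $Y\subseteq\Omega$, it follows that $\vol(Y)(1-\vol Y)\lesssim\sum_{\gamma\in\cS}\vol(Y\triangle\gamma Y)$. Integrating over the level sets of a real function $F$ gives the Poincar\'e inequality
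\begin{equation}\label{eq:poincare}
\Big\|F-\int_\Omega F\Big\|_1\lesssim\sum_{\gamma\in\cS}\|F\circ\gamma-F\|_1 .
\end{equation}

\section{Diophantine approximation and counting torsion points}

Let $S\subseteq\N$ be finite, let $\psi:S\to(0,1]$, and let $B\subseteq U(\R)$ be an open ellipsoid centered at the origin. For $x\in\Omega$, put
\[
F_B(x)=\sum_{q\in S}\#\{u\in U(\Q):\den(u)=q,\ u-x\in\psi(q)B\},\qquad\Psi_S=\sum_{q\in S}\varphi_X(q)\psi(q)^d .
\]
The main theorems follow from the next statement, which is proved in Sections~\ref{sec:pairs} and~\ref{sec:counting}.

\begin{proposition}\label{prop:torus}
There exists $\delta>0$ such that, if $\Psi_S\geq1$, then
\[
\|F_B-\vol(B)\Psi_S\|_1\lesssim\Psi_S^{1-\delta}.
\]
The implied constant depends only on $X$ and on upper and lower bounds for the semi-axes of $B$.
\end{proposition}

For $x\in X(\R)$, let $1-\gap(x)$ be the ratio of the second largest to the largest absolute value of a Pl\"ucker coordinate. The coordinates of $u\be$ other than the first are non-zero homogeneous polynomials of positive degree. Using polar coordinates in each chart, we get
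\begin{equation}\label{eq:gap}
\vol\{x:\gap(x)\leq\eta\}\lesssim\eta .
\end{equation}

\begin{lemma}\label{lem:transfer}
There exist $C,\eps_0>0$ with the following property. Suppose that $\psi\leq\eta\leq1$ on $S$ and that $\Psi_S\geq1$. Outside a set of measure $O(\Psi_S^{-\eps_0})$, every $x$ with $\gap(x)>C\eta$ satisfies
\[
\#\{v:H(v)\in S,\ d(x,v)<\psi(H(v))\}=\varkappa(x)\Psi_S\big(1+O(\eta+\Psi_S^{-\eps_0})\big).
\]
\end{lemma}

\begin{proof}
We may assume that $\Psi_S$ is large. By Weyl symmetry, we may also assume that the first coordinate of $x$ is the largest, so that $x\in[-1,1]^d\subseteq U(\R)$. If $C$ is large, the first coordinate remains the largest on the neighborhoods of $x$ considered below. On these neighborhoods $H=\den$.

Let $B_x$ be the unit ellipsoid of the metric at $x$. At the origin the metric is Euclidean. The Riemannian volume is invariant under the maximal compact subgroup of $G(\R)$ that preserves $\|\cdot\|_2$. Since $\langle U\rangle=\iota\varpi$, it therefore equals $\|u\be\|_2^{-\iota}du$. Hence $\vol(B_x)=\varkappa(x)$.

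Put $\eps_0=\delta/(d+2)$, with $\delta$ from Proposition~\ref{prop:torus}, and $K=\Psi_S^{\eps_0}$. Cover $[-1,1]^d$ by $O(K^d)$ cubes of side $1/K$. On a cube with center $x_0$, the number to be estimated lies between $F_{B^-}(x)$ and $F_{B^+}(x)$, where $B^\pm=(1\pm O(\eta+1/K))B_{x_0}$. By Markov's inequality, each of these two functions is within $\Psi_S/K$ of its mean outside a set of measure $O(K\Psi_S^{-\delta})$. The union of the exceptional sets has measure $O(K^{d+1}\Psi_S^{-\delta})=O(\Psi_S^{-\eps_0})$.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C}]
Theorem~\ref{thm:C} is Lemma~\ref{lem:transfer} for $S=\{q\}$, combined with \eqref{eq:gap}.

A point of height $q$ has denominator $q$ and lies in $[-1,1]^d$ in one of the standard charts. So there are $O(\varphi_X(q))$ such points. The Borel--Cantelli lemma gives the convergence case of Theorem~\ref{thm:A}.

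For Theorem~\ref{thm:B}, let $D=\max(\iota+1,2/\eps_0)$. For $l\geq1$, consider the finite, possibly empty, interval of integers
\[
I_l=\{T:l^D\leq\Psi(T)<(l+1)^D\}.
\]
For each endpoint $T$ of $I_l$, apply Lemma~\ref{lem:transfer} to $S=\{l<q\leq T:\psi(q)>0\}$, with $\eta_l=\sup_{q>l}\psi(q)$. The heights $q\leq l$ contribute $O_\psi(l^\iota)$ to both $\cN_\psi$ and $\Psi$. The exceptional sets have measure $O(l^{-2})$, and $\eta_l\to0$. So for almost every $x$ and all large $l$,
\[
\cN_\psi(x,T)=\varkappa(x)\,l^D\big(1+O_\psi(\eta_l+1/l)\big)
\]
at both endpoints of $I_l$. Since $\cN_\psi(x,T)$ is non-decreasing in $T$, this holds on all of $I_l$. Theorem~\ref{thm:B} follows with $\eps=1/D$.

For the divergence case of Theorem~\ref{thm:A}, replace $\psi$ by $\min(\psi,\varphi_X^{-1/d})$. This function tends to zero and the series still diverges, so Theorem~\ref{thm:B} applies.
\end{proof}

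\section{Close pairs of rational points}\label{sec:pairs}

The purpose of this section is to prove the following estimate.

\begin{proposition}\label{prop:pairs}
For every $K\geq1$ there is a subset of $U(\Q)/U(\Z)$, whose elements we call $K$-regular, with the following properties.
\begin{enumerate}
\item[(i)] For every $q$, at most $O(\varphi_X(q)/K)$ points of $A_q$ are not $K$-regular.
\item[(ii)] For every finite $S\subseteq\N$ and every $r>0$, the number of pairs $(u,w)\in A_S\times U(\Q)$ such that $\|w\|\leq r$ and both $u$ and $u+w$ are $K$-regular points of $A_S$ is
\[
\lesssim K^C\big(|A_S|+r^d|A_S|^2\big).
\]
\end{enumerate}
\end{proposition}

Suppose first that $\rho=1$, so that $X=\mathbb P^d$, and call every point regular. The differences of points of $A_q$ and $A_{q'}$ lie in $\operatorname{lcm}(q,q')^{-1}\Z^d$, and each occurs at most $\gcd(q,q')^d$ times. So there are $O((rqq')^d)$ pairs with $w\neq0$. Since $\varphi_X(q)\asymp q^d$ for $d\geq2$, this proves the proposition. From now on $\rho\geq2$, except in Lemma~\ref{lem:generic}(i).

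\subsection{Regular points}
Outside type $A$, we call every point regular.

For $X=\Gr_{k,k+m}$, let $(\bb_i)$ be the standard basis of $\Q^{k+m}$, and let the positive roots be the lower triangular ones. Then $\be=\bb_1\wedge\dots\wedge\bb_k$ and $U=\operatorname{Hom}(\Q^k,\Q^m)$, and the point $[u\be]$ is the graph of $u$. For $u\in A_q$, the lattice
\[
\Lambda_u=\{y\in\Z^k:uy\in\Z^m\}
\]
has index $q$ in $\Z^k$. Likewise, the lattice $\Lambda_{u^t}$ of the transpose has index $q$ in $\Z^m$. Put $K_q=K\sigma(q)/q$, so that $K_q\leq K\lambda(q)$. We call $u$ \emph{$K$-regular} if the non-zero vectors of $\Lambda_u$ have length at least $q^{1/k}/K_q$, and those of $\Lambda_{u^t}$ have length at least $q^{1/m}/K_q$. This condition is invariant under $\cW$.

\begin{proof}[Proof of Proposition~\ref{prop:pairs}(i)]
The two conditions are treated in the same way, so consider $\Lambda_u$. For $u$ uniform in $A_q$, its distribution is invariant under $\SL_k(\Z)$, and we may restrict to one orbit. After dividing by a scalar, we may assume that $\Lambda$ is uniform in an orbit of sublattices of index $q_0\mid q$ for which $\Z^k/\Lambda$ is generated by $k-1$ elements. We must bound the probability that $\Lambda$ has a non-zero vector shorter than $R=q_0^{1/k}/K_q$.

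A shortest vector has the form $cy$, with $y$ primitive in $\Z^k$ and $c\mid q_0$. The $c$-torsion of $\Z^k/\Lambda$ has order at most $c^{k-1}$. The group $\SL_k(\Z)$ is transitive on the primitive vectors modulo $q_0$, which have density at least $1/\zeta(k)$. So $\mathbb P(cy\in\Lambda)\lesssim c^{k-1}/q_0$. The required probability is therefore
\[
\lesssim\sum_{c\mid q_0}\Big(\frac Rc\Big)^k\frac{c^{k-1}}{q_0}\leq K_q^{-k}\,\frac{\sigma(q)}q\leq\frac1K.\qedhere
\]
\end{proof}

\subsection{Averaging over a unipotent group}
Fix $q,q'\geq1$ and $r>0$, and put
\[
Q=qq',\qquad Z=rQ^{\beta/2}.
\]
We count the pairs $(u,w)$ with $w\neq0$ for which $u\in A_q$ and $u+w\in A_{q'}$ are regular. By Lemma~\ref{lem:gauss} and invariance under $\cW$, at the cost of multiplying $r$ and the count by constants, it suffices to bound the following numbers. For $1\leq j\leq\rho$, let $P_j$ count those pairs for which
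\[
w=n\cdot t,\qquad t\in(\Q^\times)^j,\quad|t_i|\leq r,\qquad n\in N_{\leq j}(\Q)\text{ in a fixed bounded set}.
\]

Let $\cU_j=U\rtimes N_{\leq j}$ and $\xi=un\in\cU_j(\Q)$. Then $u\be=\xi\be$ and $(u+w)\be=\xi t\be$. The map from $(u,n)$ to the class of $\xi$ in
\[
\cU_j(\Z)\backslash\cU_j(\Q)=\cU_j(\widehat\Z)\backslash\cU_j(\Af)
\]
has fibers of bounded cardinality. Hence $P_j\lesssim E_j(q,q';r,\dots,r)$, where
\begin{equation}\label{eq:Ej}
E_j(q,q';r_1,\dots,r_j)=\sum_{\substack{t\in(\Q^\times)^j\\|t_i|\leq r_i}}\vol\{\xi\in\cU_j(\Af):\den(\xi\be)=q,\ \den(\xi t\be)=q'\}.
\end{equation}

\subsection{Differences of maximal rank}
Let $p$ be a prime, and let $p^l$ and $p^{l'}$ be the exact powers of $p$ dividing $q$ and $q'$. Choose $u,u'\in U(\Q_p)$ independently and uniformly subject to $\|u\be\|_p=p^l$ and $\|u'\be\|_p=p^{l'}$. These two sets have volumes $\varphi_X(p^l)$ and $\varphi_X(p^{l'})$. Put $w_p=u'-u$.

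\begin{lemma}\label{lem:bad}
For all sufficiently small $\delta>0$ and all $1\leq i\leq\rho$,
\[
\E\,|\Delta_i(w_p)|_p^{-\delta}\leq(1+Cp^{-1/2})\,p^{-\delta(l+l')i/\rho}.
\]
\end{lemma}

\begin{proof}
Write $\|u\|_+=\max(1,\|u\|_p)$. We first show that $\|u\|_+$ is usually equal to $p^l$. This is clear if $l=0$. If $l\geq1$, then Lemma~\ref{lem:gauss}, \eqref{eq:jac} and \eqref{eq:smith} show that the set where $\|u\|_+=p^{l-c}$ has volume
\[
\lesssim(c+1)^\rho p^{(l-c)(1+d_1)+c(1+d_2)}=(c+1)^\rho p^{l(\iota-1)-ac}.
\]
By \eqref{eq:phisize} and $a\geq2$, we obtain
\begin{equation}\label{eq:cyclic}
\E\,(p^l/\|u\|_+)^\delta\leq1+C/p\qquad(0<\delta\leq1/2).
\end{equation}

Fix a word $\mu(x)=x_{\theta_1}(x_1)x_{\theta_2}(x_2)\cdots$ in the root subgroups of $M$. We take it long enough that, over any ring, its values include all products $s\,\theta^\vee(c)\,n\,s'$, where $s,s'\in\cW$, $n\in N$, $\theta$ is a root of $M$ and $c$ is a unit. Let $x,x'$ and $y\in U(\Z_p)$ have independent uniform coordinates in $\Z_p$. The law of $\Delta_i(w_p)$ is that of
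\[
f(x,x',y)=\Delta_i\big(\mu(x')\cdot u'-\mu(x)\cdot u+y\big).
\]

For fixed $u$ and $u'$, this is a polynomial of bounded degree. Its norm $\|f\|$ is at least its absolute value at any point with coordinates in the ring of integers of $\overline\Q_p$. We choose such a point as follows. By Lemma~\ref{lem:gauss}, we can make $u$ and $u'$ diagonal, with entries $t_h$ and $t'_h$ in decreasing order. We then rescale $t_1',t_2'$ by units $c^{-1},c$, using a root of $N_1$ that has product $1$ with $\gamma_2$. Next we exchange these two entries, using (b). Finally, we take $y$ diagonal.

If the residues of $c$ and of the entries of $y$ are generic, there is no cancellation in the resulting diagonal element. Its first entry has absolute value at least $\|u\|_+$, its second at least $\|u'\|_+$, and the others at least one. Hence $\|f\|\geq\|u\|_+\|u'\|_+$ for $i\geq2$. For $i=1$, symmetry gives $\|f\|\geq\max(\|u\|_+,\|u'\|_+)$. As $\rho\geq2$, in all cases
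\[
\|f\|\geq(\|u\|_+\|u'\|_+)^{i/\rho}.
\]
The result follows from Lemma~\ref{lem:poly} and \eqref{eq:cyclic}.
\end{proof}

\begin{lemma}\label{lem:generic}
\begin{enumerate}
\item[(i)] For every minuscule $X$, including $\mathbb P^1$, and all $r_i>0$,
\[
E_\rho(q,q';r_1,\dots,r_\rho)\lesssim\lambda(Q)\,\varphi_X(q)\varphi_X(q')\prod_ir_i^{1+d_i}.
\]
The left side vanishes if $Qr_1\cdots r_\rho<1$.
\item[(ii)] If $\rho\geq2$, there is $\delta\in(0,1)$ such that
\[
E_\rho(q,q';r,\dots,r)\lesssim\varphi_X(q)\varphi_X(q')\,r^d\big(1+\lambda(Q)Z^{-\delta}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The vanishing follows from \eqref{eq:submult} and the product formula, because $t_1\cdots t_\rho$ is a coordinate of $(n\cdot t)\be$.

\smallskip
\emph{Local densities.} The volume in \eqref{eq:Ej} is a product $\prod_pf_p(t)$. The $\Z_p$-points of the adjoint torus preserve $\|u\be\|_p$. By (c), they rescale $t_1,\dots,t_\rho$ by arbitrary units. So $f_p(t)$ depends only on the valuations of the $t_i$.

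For $\bk\in\Z^\rho$, put
\[
\pi_p(\bk)=(1-1/p)^{-\rho}\,\mathbb P\big(v_p(\Delta_i(w_p))=k_i\text{ for all }i\big).
\]
If $k_i=v_p(t_1\cdots t_i)$ for all $i$, then \eqref{eq:jac} gives
\[
f_p(t)=\varphi_X(p^l)\varphi_X(p^{l'})\,\pi_p(\bk)\prod_i|t_i|_p^{-1-d_i}.
\]
Put $D_i=|t_1\cdots t_i|$ and $R_i=r_1\cdots r_i$. Let $c_i=a$ for $i<\rho$, and $c_\rho=1+b$. Then $c_i\geq1$ and $\prod_iR_i^{c_i}=\prod_ir_i^{1+d_i}$. By the product formula,
\begin{equation}\label{eq:sumD}
E_\rho\leq2^\rho\varphi_X(q)\varphi_X(q')\sum_{\substack{D\in\Q_{>0}^\rho\\D_i\leq R_i}}\ \prod_iD_i^{c_i}\prod_p\pi_p(v_p(D)).
\end{equation}

\emph{Primes not dividing $Q$.} For these primes, $w_p$ is uniform in $U(\Z_p)$. So $\pi_p$ is supported on vectors with non-negative entries, and $\pi_p(0)=1$. We compare it with $g_p(\bk)=p^{-|\bk|}$, where $|\bk|=\sum k_i$, which has the same total mass.

The $\Delta_i$ are distinct absolutely irreducible polynomials. The Lang--Weil estimate therefore gives $\pi_p(\bk)=1/p+O(p^{-3/2})$ when $|\bk|=1$. It follows that $(\pi_p-g_p)_+$ has total mass $O(p^{-3/2})$. By Lemma~\ref{lem:poly}, we also have $\pi_p(\bk)\lesssim p^{-\delta_0|\bk|}$ for some $\delta_0>0$. So $h_p=\mathbf 1_{\{0\}}+(\pi_p-g_p)_+$ satisfies
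\[
\pi_p\leq g_p*h_p,\qquad\sum_{\bk}h_p(\bk)p^{\delta|\bk|}=1+O(p^{-5/4})
\]
for small $\delta$. For a vector $D'$ of positive integers coprime to $Q$, let $h(D')=\prod_{p\nmid Q}h_p(v_p(D'))$. Then
\begin{equation}\label{eq:h}
\sum_{D'}h(D')\,(D_1'\cdots D'_\rho)^\delta\lesssim1 .
\end{equation}

\emph{Summation.} In \eqref{eq:sumD}, write $D_i=y_iD_i'D_i''$. Here $y_i$ is an integer coprime to $Q$ with weight $1/y_i$, the vector $D'$ has weight $h(D')$, and the primes dividing $Q$ are accounted for by the random variables
\[
D_i''=\prod_{p\mid Q}|\Delta_i(w_p)|_p^{-1},
\]
with the $w_p$ independent. Put $x_i=R_i/(D_i'D_i'')$. For $y_i\leq x_i$ we have $D_i^{c_i}/y_i\leq R_i^{c_i}/x_i$, since $c_i\geq1$. Therefore
\begin{equation}\label{eq:sieve}
E_\rho\lesssim\varphi_X(q)\varphi_X(q')\prod_ir_i^{1+d_i}\ \sum_{D'}h(D')\,\E\prod_is(x_i),
\end{equation}
where
\[
s(x)=\frac Q{\varphi(Q)}\cdot\frac{\#\{1\leq y\leq x:\gcd(y,Q)=1\}}x .
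\]
The trivial bound $s(x)\leq Q/\varphi(Q)$ proves (i).

By M\"obius inversion, for $0<\delta\leq1/2$,
\[
s(x)\leq1+\frac Q{\varphi(Q)}\sum_{\substack{c\mid Q\\c\text{ squarefree}}}\min\Big(\frac1x,\frac1c\Big)\leq1+\lambda(Q)x^{-\delta}.
\]
Together with the trivial bound, this gives $\prod_is(x_i)\leq1+\lambda(Q)\sum_ix_i^{-\delta}$. Now let all $r_i$ equal $r$. By Lemma~\ref{lem:bad} and \eqref{eq:h},
\[
\sum_{D'}h(D')\,\E\,x_i^{-\delta}\lesssim\lambda(Q)\,(rQ^{1/\rho})^{-i\delta}\leq\lambda(Q)Z^{-i\delta},
\]
where we used $\beta\leq2/\rho$. As $\sum_i(1+d_i)=d$, this proves (ii) for $Z\geq1$. For $Z<1$, (ii) follows from (i).
\end{proof}

\subsection{Differences of lower rank}

\begin{lemma}\label{lem:degenerate}
Let $1\leq j<\rho$. There is $e\in(0,d)$, depending only on $X$ and $j$, such that for every $\eps>0$,
\[
P_j\lesssim_\eps K^C\lambda(Q)\gcd(q,q')^\eps\,Q^{\iota/2-1}Z^e .
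\]
\end{lemma}

\begin{proof}
\emph{A smaller flag variety.} Put $\Gamma=\gamma_1+\dots+\gamma_j$ and $\omega=\omega_j=2\varpi-\Gamma$. This weight is dominant. Let $L$ be the standard Levi subgroup whose roots are orthogonal to $\omega$, and let $\cR$ be generated by the other positive roots.

The simple factor of $L$ containing $\alpha$ defines a minuscule variety $X'$. Its representation is spanned by a subset of the basis of $V$ containing $\be$, so its denominators agree with those of $X$. We mark the objects attached to $X'$ with a prime. Then $U'=U\cap L$ is spanned by the $\theta\in\Phi_U$ with $(\theta,\Gamma)=2$, and
\[
\rho'=j,\qquad a'=a,\qquad b'=0,\qquad\iota'=2+a(j-1),\qquad\dim U'=j\iota'/2 .
\]
Put $\cU'=U'\rtimes N'$. Comparing roots, we find
\[
\cU_j=\cR\rtimes\cU',\qquad N_L=\cU'\rtimes N^0,
\]
where $N^0$ is generated by the positive roots of $M$ orthogonal to $\gamma_1,\dots,\gamma_j$. The group $N^0$ fixes $\be$ and commutes with the diagonal elements $t=(t_1,\dots,t_j)$.

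The roots of $U'$ having product $1$ with $\gamma_i$ and $\gamma_h$ are permuted by $\theta\mapsto\gamma_i+\gamma_h-\theta$. Hence $2\langle U'\rangle=\iota'\Gamma$. Every root of $U'$ is uniquely of the form $\gamma_i$, or $\gamma_i+\theta$ with $\theta$ a root of $N_i'$. Therefore
\begin{equation}\label{eq:roots}
\langle\cU'\rangle+\sum_{i\leq j}(1+d_i')\gamma_i=2\langle U'\rangle=\iota'\Gamma .
\end{equation}

\smallskip
\emph{Reduction to $X'$.} In \eqref{eq:Ej}, write $\xi=y\xi'$ with $y\in\cR(\Af)$ and $\xi'\in\cU'(\Af)$. Decompose $y$ as in \eqref{eq:iwasawa}, and write $n_L=\xi_0n_0$ with $\xi_0\in\cU'(\Af)$ and $n_0\in N^0(\Af)$. Put
\[
g=\tau^\varpi,\qquad h=\tau^\omega,\qquad\xi''=\tau\xi_0n_0\,\xi'\,n_0^{-1}\tau^{-1}.
\]
The group $\cR^-$ fixes every vector of $L\be$, and $\tau\be=g^{-1}\be$. So
\[
\den(\xi\be)=g\den(\xi''\be),\qquad\den(\xi t\be)=g\den(\xi''(\tau\cdot t)\be).
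\]
Moreover, $d\xi'=\tau^{\langle\cU'\rangle}d\xi''$. Thus the contribution of a given $y$ to $E_j(q,q';r,\dots,r)$ is
\[
\tau^{\langle\cU'\rangle}\,E'_j\big(q/g,q'/g;\tau^{\gamma_1}r,\dots,\tau^{\gamma_j}r\big).
\]
Apply Lemma~\ref{lem:generic}(i) to $X'$, and use \eqref{eq:phisize}, \eqref{eq:roots} and $\tau^\Gamma=g^2/h$. The contribution is then
\[
\lesssim\lambda(Q)\,Q^{\iota'-1}r^{j\iota'/2}\,g^2h^{-\iota'},
\]
and it vanishes unless
\begin{equation}\label{eq:support}
g\mid\gcd(q,q')\qquad\text{and}\qquad h\leq Qr^j .
\end{equation}
Integrating over $y$ by \eqref{eq:GK}, we obtain
\begin{equation}\label{eq:Pj}
P_j\lesssim\lambda(Q)\,Q^{\iota'-1}r^{j\iota'/2}\sum_{(z_\theta)}\tau^{\langle\cR\rangle-\iota'\omega}\,g^2\prod_\theta z_\theta^{-\hgt\theta},
\end{equation}
where the sum is restricted by \eqref{eq:support}.

The integer $g$ is the product of the $z_\theta$ over the roots common to $\cR$ and $U$. None of these roots is simple, because $\alpha$ belongs to $U'$. By the divisor bound, the sum over the variables attached to non-simple roots satisfies
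\begin{equation}\label{eq:nonsimple}
\sum_{\substack{(z_\theta)_{\hgt\theta\geq2}\\g\mid\gcd(q,q')}}g^2\prod_{\hgt\theta\geq2}z_\theta^{-\hgt\theta}\lesssim_\eps\gcd(q,q')^\eps .
\end{equation}
It remains to sum over the variables attached to simple roots, with the others fixed. If $\theta$ is a simple root of $\cR$ with fundamental weight $\varpi_\theta$, then $\tau^{\varpi_\theta}$ is a fixed multiple of $z_\theta$. The sum of $1/z_\theta$ over a dyadic range of $\tau^{\varpi_\theta}$ is thus $O(1)$.

\smallskip
\emph{Types $D$ and $E$.} Here $\omega$ is a fundamental weight, so $\langle\cR\rangle=\kappa\omega$ for some $\kappa$. Pair this identity with $\gamma_\rho$. The roots in $U$ contribute $\iota$, the roots in $M$ contribute $ja$, and $(\omega,\gamma_\rho)=2$. So $\kappa=(\iota+ja)/2$. By \eqref{eq:numerology}, $\iota-ja\geq2$, whence
\[
\kappa-\iota'=\tfrac12(\iota-ja)+a-2\geq1 .
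\]
The remaining sum in \eqref{eq:Pj} is therefore $O((Qr^j)^{\kappa-\iota'})$. By the last identity in \eqref{eq:numerology},
\[
Q^{\iota'-1}r^{j\iota'/2}(Qr^j)^{\kappa-\iota'}=Q^{\iota/2-1+ja/2}\,r^{j(\iota+a-2)/2}=Q^{\iota/2-1}Z^{jad/\iota}.
\]
We take $e=jad/\iota<d$.

\smallskip
\emph{Type $A$.} Here $\iota'=2j$ and $\langle\cR\rangle=(k+j)\varpi_{k-j}+(m+j)\varpi_{k+j}$. Put $h_1=\tau^{\varpi_{k-j}}$ and $h_2=\tau^{\varpi_{k+j}}$. Then
\[
h=h_1h_2,\qquad\tau^{\langle\cR\rangle-\iota'\omega}=h_1^{k-j}h_2^{m-j}.
\]

We now use regularity. Let $\mathbf f=\bb_1\wedge\dots\wedge\bb_{k-j}$. This vector is fixed by $N_L$ and $\cR^-$, so $h_1=\den(\xi\mathbf f)$. Suppose that $\xi=un$ comes from a pair counted by $P_j$. Then $n\mathbf f$ represents $\ker w$, and $h_1\xi\mathbf f$ is the primitive Pl\"ucker vector of the graph of $u$ over $\ker w$. Project this graph to $\Q^k$. We find that the lattice
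\[
\Lambda_u\cap\ker w=\Lambda_{u+w}\cap\ker w
\]
has rank $k-j$ and covolume $h_1\|n\mathbf f\|_2\lesssim h_1$, since $n$ is bounded. By Minkowski's theorem and regularity, $h_1\gtrsim(q^{1/k}/K_q)^{k-j}$, and the same holds with $q'$. Passing to annihilators gives the analogous bounds for $h_2$ from the transposes. Hence
\[
h_1\geq Y_1:=\frac{Q^{(k-j)/(2k)}}{C(K\lambda(Q))^C},\qquad h_2\geq Y_2:=\frac{Q^{(m-j)/(2m)}}{C(K\lambda(Q))^C}.
\]
These conditions depend only on the class of $\xi$ in $\cU_j(\Z)\backslash\cU_j(\Q)$. We may therefore impose them in \eqref{eq:Ej}, and so in \eqref{eq:Pj}.

Since $\beta=1/k+1/m$, we have
\[
Y:=Qr^j/(Y_1Y_2)\lesssim(K\lambda(Q))^CZ^j .
\]
Split $h_1$ and $h_2$ into dyadic ranges. As $k\leq m$, the remaining sum is
\[
\lesssim Y_1^{k-j}Y_2^{m-j}\sum_{\substack{i_1,i_2\geq0\\2^{i_1+i_2}\leq Y}}2^{i_1(k-j)+i_2(m-j)}\lesssim Q^{\iota/2-2j+j^2\beta/2}\,Y^{m-j+1/(2j)}.
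\]
Multiplying by $Q^{2j-1}r^{j^2}$ gives at most a constant times $(K\lambda(Q))^CQ^{\iota/2-1}Z^{jm+1/2}$. We take $e=jm+1/2<km=d$.
\end{proof}

\subsection{Summation over the denominators}

\begin{proof}[Proof of Proposition~\ref{prop:pairs}(ii)]
The pairs with $w=0$ contribute at most $|A_S|$. The first term in Lemma~\ref{lem:generic}(ii) contributes $O(r^d|A_S|^2)$. By \eqref{eq:phisize}, the second term is $O(\lambda(Q)Q^{\iota/2-1}Z^{d-\delta})$, which has the form of the bound in Lemma~\ref{lem:degenerate}.

Put $\mu=r^d|A_S|$. It thus suffices to show that, for each $e\in(0,d)$ and some $\eps>0$,
\begin{equation}\label{eq:goal}
r^d\sum_{q,q'\in S}\lambda(qq')\gcd(q,q')^\eps\,Q^{\iota/2-1}Z^e\lesssim\mu+\mu^2 .
\end{equation}
Let $Z_q=rq^\beta$, so that $Z^2=Z_qZ_{q'}$ and $Z_q^d=r^dq^\iota$. The left side of \eqref{eq:goal} is at most
\[
\sum_{g\geq1}g^\eps\,\Sigma_g^2,\qquad\text{where}\quad\Sigma_g=\sum_{q\in S,\ g\mid q}\frac{\lambda(q)Z_q^{(d+e)/2}}q .
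\]
Fix $D_0>2d/(d-e)$ and put $\eps=1/(2D_0)$. Define
\[
\sigma_{-\eps}(q)=\sum_{g\mid q}g^{-\eps},\qquad\mu_g=\sum_{q\in S,\ g\mid q}\frac{r^d\varphi_X(q)}{\sigma_{-\eps}(q)}.
\]
Then $\sigma_{-\eps}(q)\leq\lambda(q)$, $\mu_g\leq\mu$, and $\sum_gg^{-\eps}\mu_g=\mu$.

By \eqref{eq:phisize} and H\"older's inequality with an exponent $D\geq2$, the part of $\Sigma_g$ over any range of $q$ is at most
\[
\mu_g^{1-1/D}\Big(\sum_{g\mid q}\frac{\lambda(q)}q\,Z_q^{\,d-D(d-e)/2}\Big)^{1/D},
\]
where the inner sum runs over the same range. We use $D=2$ for the range $Z_q\leq1$, and $D=D_0$ for the range $Z_q>1$. The exponent of $Z_q$ is positive in the first case and negative in the second. By the Cauchy--Schwarz inequality,
\[
\sum_{q\leq x,\ g\mid q}\lambda(q)\lesssim xg^{-1/2}.
\]
Summing dyadically, we see that the inner sum is $O(g^{-1/2})$ in both cases. Hence $\Sigma_g^2\lesssim g^{-2\eps}\mu_g(1+\mu)$, and \eqref{eq:goal} follows.
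\end{proof}

\section{From spectral gap to counting}\label{sec:counting}

In this section we prove Proposition~\ref{prop:torus}. Constants may depend on the bounds for the semi-axes of $B$. Let $\chi_r$ be the uniform probability density on $rB$, periodized to $\Omega$.

\subsection{A single scale}

\begin{lemma}\label{lem:single}
Proposition~\ref{prop:torus} holds if $r/2<\psi\leq r$ on $S$ for some $r\in(0,1]$.
\end{lemma}

\begin{proof}
Suppose first that $\psi=r$ on $S$. Let $\nu$ be the uniform probability measure on $A_S$, and put $R=\Psi_S^{1/d}$. We must show that $\|\nu*\chi_r-1\|_1\lesssim R^{-\delta}$.

Consider the finer scale $r'=r/R=|A_S|^{-1/d}$. For $K\geq1$, let $\nu'$ be the restriction of $\nu$ to the $K$-regular points. By Proposition~\ref{prop:pairs}, the measure $\nu-\nu'$ has mass $O(1/K)$, and
\[
\|\nu'*\chi_{r'}\|_2^2\lesssim\frac{K^C\big(|A_S|+r'^d|A_S|^2\big)}{|A_S|^2\,r'^d}\lesssim K^C .
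\]

Let $|f|\leq1$, and put $f_0=f*\chi_r-\int f$. Then $\int f\,(\nu*\chi_r-1)=\nu(f_0)$. The function $f_0$ has mean zero, is bounded by $2$, and has Lipschitz constant $O(1/r)$. So for $l\geq0$, the function $\Pi^lf_0$ is bounded by $2$, has Lipschitz constant $O(C^l/r)$, and has $L^2$ norm at most $2\vartheta^l$. Since $\nu$ is invariant under $M(\Z)$,
\[
\nu(f_0)=\nu(\Pi^lf_0)=\int_\Omega(\nu*\chi_{r'})\,\Pi^lf_0+O(C^l/R)=O\big(K^{-1}+K^C\vartheta^l+C^l/R\big).
\]
Choosing $l$ with $C^l\asymp R^{1/2}$, and then $K$ a small power of $R$, gives the claim.

In general, divide $(r/2,r]$ into $J=\lceil\Psi_S^{1/4}\rceil$ equal intervals, and round $\psi$ up to their endpoints. This changes $F_B$ by $O(\Psi_S/J)$ in $L^1$. It also divides $S$ into $J$ classes $S'$, on each of which $\psi$ is constant. The classes with $\Psi_{S'}<\Psi_S^{1/2}$ have total mass $O(\Psi_S^{3/4})$. Each of the other classes is counted with relative error $O(\Psi_S^{-\delta})$, by the first case.
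\end{proof}

\subsection{Orthogonality of the scales}

\begin{proof}[Proof of Proposition~\ref{prop:torus}]
Write $\Psi=\Psi_S$. For $l\geq0$, let
\[
S_l=\{q\in S:2^{-l-1}<\psi(q)\leq2^{-l}\},\qquad\Psi_l=\Psi_{S_l}.
\]
By Lemma~\ref{lem:single}, the scales with $\Psi_l>\Psi^{1/2}$ contribute a total error
\[
\lesssim\sum_{\Psi_l>\Psi^{1/2}}\Psi_l^{1-\delta}\leq\Psi^{1-\delta/2}.
\]
Remove these scales, and let $F$ be the counting function of the remaining ones. For these,
\begin{equation}\label{eq:small}
\sum_l(\Psi_l+\Psi_l^2)\lesssim\Psi^{3/2}.
\end{equation}

By \eqref{eq:poincare}, it suffices to bound $\|F\circ\gamma-F\|_1$ for $\gamma\in\cS$. Each $A_q$ is invariant under $\gamma$. So $F\circ\gamma-F$ is the sum, over the remaining $q$ and over $u\in A_q$, of the periodized bumps
\[
f_u(x)=\big(\mathbf 1_{\gamma^{-1}B}-\mathbf 1_B\big)\Big(\frac{x-u}{\psi(q)}\Big).
\]
Each bump has integral zero, since $\gamma$ preserves volume.

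Let $K=2^J$ with $J\geq1$ an integer. By Proposition~\ref{prop:pairs}(i), the bumps at points that are not $K$-regular contribute $O(\Psi/K)$ in $L^1$. Let $G_l$ be the sum of the bumps at the $K$-regular points of $A_{S_l}$. By Proposition~\ref{prop:pairs}(ii),
\begin{equation}\label{eq:Gl}
\|G_l\|_2^2\lesssim K^C(\Psi_l+\Psi_l^2).
\end{equation}

Translate the dyadic grid of $\Omega$ by a uniformly random vector. Let $\E_l$ be the operator that averages over the cubes of side $2^{-l}$, with $\E_l=\E_0$ for $l<0$. For $u\in A_{S_l}$, we have
\[
\|f_u-\E_{l+J}f_u\|_1\lesssim2^{-ld}/K .
\]
Also, $\E_{l-J}f_u$ vanishes unless $l>J$ and the support of $f_u$ meets the boundary of a cube of side $2^{J-l}$. This happens with probability $O(1/K)$. Hence, for some choice of the grid, the functions $G_l'=(\E_{l+J}-\E_{l-J})G_l$ satisfy
\[
\sum_l\|G_l-G_l'\|_1\lesssim\Psi/K .
\]

The operators $\E_{l+J}-\E_{l-J}$ are orthogonal projections. Their ranges are orthogonal when the indices $l$ differ by at least $2J$. So \eqref{eq:small} and \eqref{eq:Gl} give
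\[
\Big\|\sum_lG_l'\Big\|_2^2\lesssim J\sum_l\|G_l\|_2^2\lesssim K^C\Psi^{3/2}.
\]
Altogether, $\|F\circ\gamma-F\|_1\lesssim\Psi/K+K^C\Psi^{3/4}$. Taking $K$ comparable to a small power of $\Psi$ completes the proof.
\end{proof}

\section{Applications}

\subsection{Grassmann varieties}
For $X=\Gr_{k,n}$, the numbers $\hgt\theta$ with $\theta\in\Phi_U$ are the $i+j-1$ with $1\leq i\leq k$ and $1\leq j\leq n-k$. The product \eqref{eq:phi} telescopes to
\[
\sum_{q\geq1}\frac{\varphi_X(q)}{q^s}=\prod_{i=0}^{k-1}\frac{\zeta(s-n+k-i)}{\zeta(s-i)}.
\]
If $2\leq k\leq n-2$, this gives $\varphi_X(p^l)=p^{l(n-1)}(1+p^{-1}+O(p^{-2}))$, uniformly in $l\geq1$. With the lower bound in \eqref{eq:phisize}, we get $\varphi_X(q)\asymp q^{n-2}\sigma(q)$. Theorem~\ref{thm:Gr} now follows from Theorem~\ref{thm:A}.

\subsection{Hausdorff measures and restricted heights}
The convergence case of Theorem~\ref{thm:Jarnik} follows by covering $W(\psi)$ with the balls that define it. Suppose that the series diverges. If $\psi$ does not tend to zero, then $W(\psi)$ has full measure by Theorem~\ref{thm:A}. Otherwise, Theorem~\ref{thm:A} shows that $W(\psi^{s/d})$ has full measure. The mass transference principle \cite{BV} states that if the limsup of the balls $B(x_i,r_i^{s/d})$ has full measure and $r_i\to0$, then the limsup of the balls $B(x_i,r_i)$ has infinite $s$-dimensional measure. This proves Theorem~\ref{thm:Jarnik}.

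For example, let $S\subseteq\N$ be any infinite set, and put $\nu=\inf\{s:\sum_{q\in S}q^{-s}<\infty\}$. Allow only approximations whose height lies in $S$. Then almost every point has Diophantine exponent $(\iota-1+\nu)/d$. For larger $\tau$, the points that have infinitely many such approximations with $d(x,v)<H(v)^{-\tau}$ form a set of Hausdorff dimension $(\iota-1+\nu)/\tau$.

\subsection{The Euclidean height}\label{sec:Euclid}
Let $\psi$ be non-increasing on $(0,+\infty)$ and tend to zero, and suppose that $\int_1^\infty\psi(y)^dy^{\iota-1}dy$ diverges. Let $\cN^{\mathrm{eu}}_\psi$ be the counting function for the Euclidean height. As $v\to x$, the ratio of the two heights of $v$ tends to $c(x)=\|\mathbf x\|_2/\|\mathbf x\|_\infty$. So, for rational numbers $0<c_1<c(x)<c_2$, the quantity $\cN_\psi^{\mathrm{eu}}(x,T)$ lies between $\cN_{\psi(c_2\cdot)}(x,T/c_2)$ and $\cN_{\psi(c_1\cdot)}(x,T/c_1)$, up to a bounded error.

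Let $c_X$ be the residue of \eqref{eq:phi} at $s=\iota$, so that $\sum_{q\leq y}\varphi_X(q)\sim c_Xy^\iota/\iota$. Apply Theorem~\ref{thm:B} and partial summation to both bounds, and let $c_1$ and $c_2$ tend to $c(x)$. The factor $c(x)^\iota$ in $\varkappa(x)$ cancels, and for almost every $x$,
\[
\cN_\psi^{\mathrm{eu}}(x,T)\sim\frac{\pi^{d/2}}{\Gamma(\frac d2+1)}\,c_X\int_1^T\psi(y)^dy^{\iota-1}\,dy .
\]
On Grassmann varieties, this is the main term of Pfitscher and Yu \cite{PY} for subspaces of equal dimension.

\end{document}
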